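\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\cyl}{\mathrm{cyl}}
\newcommand{\dd}{\mathbf{d}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Uniqueness and stability of ancient ovals of the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the compact $\kappa$-solutions of the Ricci flow whose tangent flow at $-\infty$ is a round cylinder $\R^k\times S^{n-k}$, for all $1\leq k\leq n-2$. Up to scaling they form a $(k-1)$-parameter family of $\mathbb{Z}_2^k\times \mathrm{SO}(n-k+1)$-symmetric ovals. This includes the bubble-sheet ovals in dimension four. The proof combines the recent asymptotic analysis of Bamler and Lai with a Liouville theorem for the linearized flow on arbitrary $\kappa$-solutions, and with a comparison principle for the harmonic map heat flow.
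\end{abstract}

\maketitle

\section{Introduction}

The theorem of Bamler-Kleiner \cite{BK} that 3-dimensional Ricci flow through singularities is unique, and its extension to higher dimensions by Haslhofer \cite{Has}, both depend on knowing the ancient solutions that model regions of high curvature. In the situations treated there, the only cylinder that occurs is the neck $\R\times S^{n-1}$. The compact models asymptotic to it are Perelman's ovals, by Brendle-Daskalopoulos-Sesum \cite{BDS} and Brendle-Daskalopoulos-Naff-Sesum \cite{BDNS}. Without positive isotropic curvature one also meets the cylinders $\R^k\times S^{n-k}$ with $k\geq 2$. The first of them is the bubble-sheet $\R^2\times S^2$, for which Haslhofer \cite{Has4} constructed a one-parameter family of compact solutions and proposed a conjectural classification.\\

In this paper, we classify the compact solutions for all $n$ and $k$. By a \emph{$\kappa$-solution} we mean a nonflat complete ancient Ricci flow with nonnegative curvature operator that has bounded curvature on compact time intervals and is $\kappa$-noncollapsed at all scales. It is \emph{asymptotically $(n,k)$-cylindrical}, where $1\le k\le n-2$, if for some point $p$ the pointed manifolds $(M,|t|^{-1}g_t,p)$ converge smoothly to the round cylinder $\R^k\times S^{n-k}$ as $t\to-\infty$. If moreover $M$ is compact, we call it an \emph{oval}. Bamler-Lai \cite{BL} recently attached to every asymptotically $(n,k)$-cylindrical flow an invariant $\mathsf Q=(q_1,\ldots,q_k)$, $0\leq q_1\leq\ldots\leq q_k$, which determines its cylindrical region to all orders in $1/\log|t|$. They also realized each value of $\mathsf Q$ by a symmetric $\kappa$-solution $M_{\mathsf Q}$, which is compact exactly when $q_1>0$. They left open whether there are other compact solutions.

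\begin{theorem}[uniqueness of ancient ovals]\label{thm_uniq}
Every oval is isometric, after a translation in time, to $M_{\mathsf Q}$ for a unique $\mathsf Q$ with $0<q_1\leq\ldots\leq q_k$. In particular, it is diffeomorphic to $S^n$ and invariant under $\mathbb{Z}_2^k\times\mathrm{SO}(n-k+1)$.
\end{theorem}

For $k=1$ this is known \cite{BDS,BDNS}. For $k\geq 2$ we are not aware of any earlier uniqueness result. The corresponding results for mean curvature flow are due to Angenent-Daskalopoulos-Sesum \cite{ADS}, Choi-Daskalopoulos-Du-Haslhofer-Sesum \cite{CDDHS} and Choi-Haslhofer \cite{CH}, and in general to Bamler-Lai \cite{BL_mcf}. In dimension four, Theorem \ref{thm_uniq} settles the compact bubble-sheet case of the classification problem from \cite{Has4}:

\begin{cor}[bubble-sheet ovals]\label{cor_4d}
The compact 4-dimensional $\kappa$-solutions asymptotic to $\R^2\times S^2$ are $\mathbb{Z}_2^2\times\mathrm{SO}(3)$-symmetric flows on $S^4$. Up to isometry, scaling and translation in time, they are parametrized bijectively by $q_1/q_2\in(0,1]$.
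\end{cor}

Uniqueness will be deduced from a stability result. For a tensor at time $t$ we write $\|h\|_{C^l}=\sum_{j\leq l}\sup |t|^{j/2}|\nabla^jh|$.

\begin{theorem}[stability of ancient ovals]\label{thm_stab}
For every oval $(M,g_t)$ there are $C<\infty$ and $t_\ast<0$ with the following property. Let $t_1\leq t_0\leq t_\ast$, and let $\tilde g$ be a metric on $M$ with $\eps:=\|\tilde g-g_{t_1}\|_{C^4}\leq(\log|t_1|)^{-C}$. Then the Ricci flow $\tilde g_s$ starting from $\tilde g$ satisfies
\[
\|\psi^\ast\tilde g_s-g_{t_0}\|_{C^2}\leq(\log|t_1|)^{C}\eps
\]
for some time $s$ and some diffeomorphism $\psi$.
\end{theorem}

Theorem \ref{thm_stab} rests on a Liouville theorem for the linearized flow, which gives a semi-local maximum principle as in \cite[Section 9]{BK}. In \cite{BK,Has} the Liouville theorem comes from an estimate that requires vanishing Weyl tensor. Our proof uses only nonnegative curvature. The unstable modes are removed with the help of Hessians of ancient solutions of the heat equation, which play a role similar to that of the translation Jacobi fields in \cite{CH}.

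To apply Theorem \ref{thm_stab} we must show that two ovals with the same invariant are close everywhere, and not only on their cylindrical regions. For this we cap off the cylindrical region and map both ovals to the resulting Ricci flow by harmonic map heat flow. As observed by Lee-Tam \cite{LT}, such maps remain 1-Lipschitz when the target is nonnegatively curved. Hence they exist even while they are far from isometric, and we show that they become almost isometries. No asymptotics in the tip regions are needed.\\

The results that we take from \cite{BL} are listed in Section \ref{sec_back}. We do not treat quotients of cylinders or noncompact solutions; for noncompact steady solitons in dimension four see \cite{Deng}.

\section{The proofs}

\subsection{Background}\label{sec_back}

Put $m=n-k$ and $g_{\cyl}=dy^2+g_S$ on $\R^k\times S^m$, where $\Rc(g_S)=\frac12g_S$. We write $\tau=-\log|t|$ and $\square=\partial_t-\Delta$, and
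\[
P(x,t,\varrho)=B_t(x,\varrho)\times[t-\varrho^2,t],\qquad P_L(x,t)=P(x,t,LR(x,t)^{-1/2}).
\]
A \emph{$\delta$-neck at scale $\varrho$} is a region on which $\varrho^{-2}g$ is $\delta$-close in $C^{\lfloor1/\delta\rfloor}$ to $g_{\cyl}$ on $\{|y|<1/\delta\}$. Constants may depend on the ovals under consideration. Statements about ovals are for $\tau\leq\tau_\ast$, where $\tau_\ast$ is sufficiently negative.

On $\kappa$-solutions $\partial_tR\geq0$, by Hamilton's Harnack inequality. Pointed $\kappa$-solutions normalized by $R=1$ form a compact space \cite[Section 11]{Per}. Here the limits have bounded curvature, since this holds for every complete noncollapsed ancient flow with $\Rm\geq0$ \cite{CL}. In particular $|\partial_tR^{-1}|\leq C$, and $R/R(x,t)$ is bounded above and below on $P_L(x,t)$. We also use distance distortion \cite[Lemma 8.3]{Per}: if $\Rc\leq\varrho^{-2}$ on the $\varrho$-balls around two points, then their distance decreases at rate at most $C/\varrho$.

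We need the following results of Bamler-Lai on asymptotically $(n,k)$-cylindrical $\kappa$-solutions.

\begin{enumerate}
\item[(B1)] \cite[Theorems 1.4, 1.5]{BL} The invariant $\mathsf Q$ is unchanged by time translations, and is multiplied by $\lambda$ if lengths are multiplied by $\lambda$. It is continuous under pointed smooth convergence to an asymptotically $(n,k)$-cylindrical limit. It vanishes exactly for the cylinder and for $\R^{k-1}\times\mathrm{Bry}$, where $\mathrm{Bry}$ is an $(m+1)$-dimensional Bryant soliton.

\item[(B2)] \cite[Theorems 1.1, 1.15]{BL} If $\mathsf Q\neq0$, then for every $A$ there are coordinates, evolving by rescaled harmonic map heat flow, in which $|t|^{-1}g_t=g_{\cyl}+u_\tau$ with\footnote{This bound is part of the finite-dimensional approximation of $u$ in \cite{BL}. It also follows from the bound on compact sets and the smallness of $u$. Indeed, $|u|$ is a subsolution for $\partial_\tau-\Delta+\frac12y\cdot\nabla-C$, while $|y|^N/|\tau|$ and $e^{|y|^2/8}$ are supersolutions for large $N$ and $|y|$.}
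\[
\textstyle\sum_{j\leq10}|\nabla^ju_\tau|\leq C(1+|y|)^C/|\tau|\qquad\text{for }|y|\leq A\sqrt{\log|\tau|}.
\]
On compact sets, up to $o(1/|\tau|)$, the tensor $u_\tau$ is the sum of a parallel tensor and of $g_S$ times a quadratic polynomial whose Hessian has size comparable to $1/|\tau|$. In particular, $|t|^{3/2}|\nabla R|\geq c/|\tau|$ somewhere on $\{|y|\leq1\}$.

\item[(B3)] \cite[Theorem 1.6]{BL} If two solutions have the same invariant, then for every $A$ their coordinates can be chosen so that the tensors $u_\tau$ differ by $O(|\tau|^{-A})$ in $C^{10}$ on $\{|y|\leq A\sqrt{\log|\tau|}\}$.

\item[(B4)] \cite[Theorem 1.7]{BL} If $\mathsf Q\neq0$ has $l$ vanishing entries, then $M_{\mathsf Q}$ is the product of $\R^l$ and a flow on $S^{n-l}$ that is invariant under the standard action of $\mathbb{Z}_2^{k-l}\times\mathrm{SO}(m+1)$. The last factor rotates the sphere of the asymptotic cylinder.

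\item[(B5)] \cite[Theorem 1.9 with $T_-\to\infty$]{BL} For every $\eps>0$ there is a $\delta>0$ such that if $(x,t)$ is the center of a $\delta$-neck at scale $\varrho$, then for all $t'\leq t$ the point $(x,t')$ is the center of an $\eps$-neck at scale $(\varrho^2+t-t')^{1/2}$.
\end{enumerate}
We also use \cite[Theorem 1.8]{BL}: for small $\eps$, a $\kappa$-solution on $(-\infty,0)$ in which some fixed point is the center of an $\eps$-neck at scale $|t|^{1/2}$ for all $t$ is the cylinder.

A worldline through $\{y=0\}$ stays near this set in the past, and so has $R=O(1/|t|)$. By distance distortion it stays within distance $O(|t|^{1/2})$ of $p$. Set
\[
\dd(x,t)=1+|t|^{-1/2}d_t(x,p).
\]
On an oval we have
\begin{equation}\label{eq_R}
c\leq|t|R\leq C\dd^2.
\end{equation}
The lower bound follows from $|\partial_tR^{-1}|\leq C$ and the compactness of $M$. The upper bound follows from Perelman's estimate $|\nabla l|^2+R\leq Cl/|t|$ for the reduced distance $l$ \cite[Section 7]{Per}, since $l$ is bounded along $p$. In particular $R(p,t)\leq CR(x,t)$ for all $x$. Hence if $R(x,t)\leq C_1K$, then for $(x',t')\in P(x,t,LK^{-1/2})$ we have
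\begin{equation}\label{eq_dist}
R(x',t')\leq CK,\qquad d_{t'}(x',p)\leq d_t(x,p)+CK^{-1/2},\qquad C=C(L,C_1).
\end{equation}

\subsection{A Liouville theorem}

Let $D_t$ be the time derivative in Uhlenbeck frames, and let $\Rm(h)_{ij}=R_{ikjl}h_{kl}$, so that $\Rm(g)=\Rc$. We consider two linear equations, each with an associated exponent $E$:
\begin{align}
D_th&=\Delta h+2\Rm(h)&&\text{for symmetric 2-tensors, with }E=2,\label{eq_L}\\
D_th&=\Delta h&&\text{for 1-forms, with }E=1.\label{eq_1}
\end{align}
The Ricci tensor solves \eqref{eq_L}. If $\square z=0$, then $dz$ solves \eqref{eq_1} and $\nabla^2z$ solves \eqref{eq_L}.

\begin{prop}[Liouville theorem]\label{prop_liou}
If an ancient solution of \eqref{eq_L} or \eqref{eq_1} on a $\kappa$-solution $(M,g_t)_{t\leq0}$ satisfies $|h|\leq R^E$, then $h\equiv0$.
\end{prop}

\begin{proof}
Note that $R$ is bounded and that $\square R^{1/2}\geq R^{3/2}/n$. Let $\lambda\leq R^E$ be one of the functions considered below, and suppose that $\lambda/R^{1/2}$ has positive supremum. Then $R$ is bounded below along a maximizing sequence. So after replacing $(M,g,h)$ by a pointed limit we may assume that the supremum is attained. For 1-forms we take $\lambda=|h|$, and get a contradiction with $\square|h|\leq0$.

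For 2-tensors, suppose that $\Lambda\geq0$ and that $h\leq\Lambda\Rc$ fails somewhere. Let $\lambda$ be the largest eigenvalue of $h-\Lambda\Rc$, and let $v$ be a unit eigenvector at the maximum point. Since the sectional curvature is nonnegative, $\Rm(h-\Lambda\Rc)(v,v)\leq\lambda\Rc(v,v)$. The maximum principle gives $0\leq(2\Rc(v,v)-R/n)\lambda$. Thus, at this point,
\begin{equation}\label{eq_touch}
\Rc(v,v)\geq \frac{R}{2n},\qquad\Lambda\Rc(v,v)<h(v,v)\leq R^2,\qquad\text{and so}\quad R\geq\frac{\Lambda}{2n}.
\end{equation}
It follows that $h\leq\Lambda\Rc$ for large $\Lambda$. Let $\Lambda_\ast\geq0$ be the least such constant, and suppose that $\Lambda_\ast>0$. Letting $\Lambda\nearrow\Lambda_\ast$ in \eqref{eq_touch}, we obtain a further limit on which $S=\Lambda_\ast\Rc-h\geq0$ has a null vector $v$ with $\Rc(v,v)>0$.

By the strong maximum principle \cite[Lemma 8.2]{Ham86} and the uniqueness of bounded solutions, the kernel of $S$ is parallel and independent of time. So the universal cover splits as $X_1\times X_2$, where $X_1$ is nonflat and $S$ vanishes on $TX_1$. The scalar curvatures of the factors therefore satisfy
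\[
\Lambda_\ast R_1\leq n(R_1+R_2)^2.
\]
The maximum principle gives $\inf R_i(\cdot,t)\leq n/(2|t|)$, and $\sup R_1(\cdot,t)\geq c/|t|$ for $t\leq-1$. Hence there are points with $c'/|t|\leq R_1\leq n/|t|$ and $R_2\leq n/|t|$. For $t\to-\infty$ this is a contradiction. So $h\leq0$, and the same argument applies to $-h$.
\end{proof}

\begin{cor}[semi-local maximum principle]\label{cor_semi}
There are $L,C$ depending only on $n,\kappa$ such that on every $\kappa$-solution, every solution of \eqref{eq_L} or \eqref{eq_1} on $P=P_L(x,t)\cap\{t'\geq t_1\}$ satisfies
\[
\frac{|h|}{R^E}(x,t)\leq\frac1{200}\sup_P\frac{|h|}{R^E}+C\sup_{P\cap\{t'=t_1\}}\frac{|h|}{R^E}.
\]
The last term is omitted if $P$ does not reach time $t_1$.
\end{cor}

\begin{proof}
Take counterexamples with $L,C\to\infty$, normalized by $R(x,t)=|h|(x,t)=1$. The local maximum principle shows that $t-t_1$ is bounded away from zero. In the limit we get a nonzero solution on a $\kappa$-solution with $|h|\leq200R^E$. Either it is ancient, or it is bounded with zero initial data. Both are impossible.
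\end{proof}

\subsection{The linearized flow on an oval}

Fix an oval $M$. By (B1) its invariant is nonzero, so we can fix coordinates as in (B2) with $A=20$. For tensors of either type put
\[
\|h\|_\tau=\sup_M\frac{|h|}{\dd^6(|t|R)^E}.
\]

\begin{lemma}[outer estimate]\label{lem_outer}
There are $D_0,C$ such that solutions of \eqref{eq_L} and \eqref{eq_1} on $[\tau_1,\tau]$ satisfy
\begin{equation}\label{eq_outer}
e^\tau\|h\|_\tau\leq Ce^{\tau_1}\|h\|_{\tau_1}+C\sup_{\tau'\in[\tau_1,\tau]}e^{\tau'}\sup_{\{\dd\leq D_0\}}|h(\tau')|.
\end{equation}
Moreover, $\|h\|_\tau\leq C(\ell)\|h\|_{\tau_1}$ if $\tau-\tau_1\leq\ell$.
\end{lemma}

\begin{proof}
We have $e^\tau\|h\|_\tau=\sup|h|/(R^E\varpi)$, where $\varpi=|t|^{E-2}(|t|^{1/2}+d_t(\cdot,p))^6$. By \eqref{eq_R} and \eqref{eq_dist}, if $\dd(x,t)\geq D_0$ with $D_0$ large, then $\varpi\leq2\varpi(x,t)$ on $P_L(x,t)$. Consider a point where $|h|/(R^E\varpi)$ is maximal over $[\tau_1,\tau]$. Either $\dd\leq D_0$ there, or Corollary \ref{cor_semi} bounds the maximum by $Ce^{\tau_1}\|h\|_{\tau_1}$. This proves \eqref{eq_outer}. The maximum principle with a cutoff function gives
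\[
\sup_{\{\dd\leq D_0\}}|h(\tau')|^2\leq C\|h\|^2_{\tau_1}+C\int_{\tau_1}^{\tau'}\|h\|_s^2\,ds,
\]
and the last claim follows from Gronwall's lemma.
\end{proof}

Let $\hat h$ be the expression of $h$ in the coordinates, rescaled so as to preserve pointwise norms. By (B2), $\partial_\tau\hat h=\mathcal L\hat h+\mathcal E\hat h$. Here $\mathcal L=\Delta-\frac12y\cdot\nabla+2\Rm$ on the cylinder, without the last term for 1-forms. The operator $\mathcal E$ is of second order, and its coefficients and their first two derivatives are bounded by $C(1+|y|)^C/|\tau|$.

The operator $\mathcal L$ is self-adjoint with discrete spectrum for the weight $e^{-|y|^2/4}$. Separation of variables shows that the 2-tensors with nonnegative eigenvalue are spanned by the following, where $\omega$ is a first spherical harmonic:
\[
\begin{array}{c|c|c|c|c|c}
\text{eigentensor}&g_S&y_ig_S&(y_iy_j-2\delta_{ij})g_S&dy_idy_j&\omega g_S\\ \hline
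\text{eigenvalue}&1&\frac12&0&0&\frac{m-2}{2m-2}\\ \hline
\text{component}&a_0&a_1&a_q&a_g&a_g
\end{array}
\]
For 1-forms the only such modes are the $dy_i$, with eigenvalue $0$.

Cut off $\hat h$ between $|y|=4\sqrt{\log|\tau|}$ and $|y|=8\sqrt{\log|\tau|}$, and project orthogonally onto these modes. We call the result $a=(a_0,a_1,a_q,a_g)$ for 2-tensors and $b$ for 1-forms, and we put $a_+=(a_0,a_1)$. Integration by parts gives
\begin{equation}\label{eq_ode}
|\partial_\tau a-\mathcal La|\leq C|\tau|^{-1}\|h\|_\tau,\qquad|\partial_\tau b|\leq C|\tau|^{-1}\|h\|_\tau.
\end{equation}
Fix $\beta$ with $\frac{m-2}{2m-2}<\beta<\frac12$.

\begin{lemma}[decay of the remaining modes]\label{lem_step}
There are $\ell,C_0$ such that solutions of \eqref{eq_L} satisfy
\begin{align}
\|h\|_{\tau+\ell}&\leq\tfrac14\|h\|_\tau+C_0|a(\tau)|,\label{eq_step1}\\
\|h\|_{\tau+\ell}&\leq\tfrac12e^{\beta\ell}\|h\|_\tau+C_0|a_+(\tau)|.\label{eq_step2}
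\end{align}
Solutions of \eqref{eq_1} satisfy \eqref{eq_step1} with $b$ in place of $a$.
\end{lemma}

\begin{proof}
Fix $\ell$ and suppose that \eqref{eq_step1} fails along a sequence with $\tau_i\to-\infty$, $C_0\to\infty$ and $\|h_i\|_{\tau_i}=1$. By Lemma \ref{lem_outer} we have $a(\tau_i)\to0$, and $\hat h_i(\tau_i+s)$ subconverges to a solution of $\partial_s\hat h=\mathcal L\hat h$ with polynomial growth. By \eqref{eq_ode} the limit is orthogonal to the listed modes. Hence it is bounded by $Ce^{-\lambda s}$ on $\{\dd\leq D_0\}$, where $C$ and $\lambda\in(0,1]$ do not depend on $\ell$. Now \eqref{eq_outer} gives $\limsup\|h_i\|_{\tau_i+\ell}\leq Ce^{-\lambda\ell}$, a contradiction for large $\ell$. The other two estimates are proved in the same way.
\end{proof}

The next proposition realizes the modes $a_+$ by translations in space and time. This is where the compactness of $M$ is essential.

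\begin{prop}[translations]\label{prop_trans}
There is a $k$-dimensional normed space $V$ of ancient solutions of $\square z=0$, modulo constants, with the following properties.
\begin{enumerate}
\item[(a)] For $z\in V$ we have $\|dz\|_\tau\leq C|b(dz)|$ and $|\tau|^{-C}|z|\leq|b(dz)|\leq|\tau|^C|z|$.
\item[(b)] At each time, $a_+$ maps $\mathcal J=\{s\Rc+\nabla^2z: s\in\R,z\in V\}$ isomorphically onto the span of $g_S$ and the $y_ig_S$. For $h=s\Rc+\nabla^2z$ we have
\[
\|h\|_\tau\leq C|a_+|,\qquad e^\tau|s|+e^{\tau/2}|z|\leq|\tau|^C|a_+|.
\]
\item[(c)] As $\tau\to-\infty$ we have $\widehat{dz}=b+o(|b|)$ and $\widehat{\nabla^2z}=a_1+o(|a_1|)$ in $C^2_{\mathrm{loc}}$, uniformly for $z\in V\setminus\{0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By \eqref{eq_step1} and \eqref{eq_ode}, for large $K$ the condition $\|h\|_\tau\leq K|b|$ on 1-forms is preserved from $\tau$ to $\tau+\ell$. While it holds, $|b|$ changes by a factor $1+O(1/|\tau|)$ in each step. At time $\tau_\ast-j\ell$ it holds for the differentials of the cut-off linear functions of $y$. Evolve these functions by the heat equation, choose a basis for which $b(\tau_\ast)$ is the standard basis, and let $j\to\infty$. The limit is the required space.

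(b) Interior estimates at the curvature scale, (a) and \eqref{eq_R} give
\begin{equation}\label{eq_upper}
\|\nabla^2z\|_\tau\leq e^{\tau/2}|\tau|^C|z|,\qquad\|\Rc\|_\tau\leq Ce^\tau.
\end{equation}
If $s\Rc+\nabla^2z=0$, then integrating the trace over $M$ gives $s=0$, and so $z$ is constant. Hence $\dim\mathcal J=k+1$.

We now argue as in Merle-Zaag \cite{MZ}. Fix $h\in\mathcal J$ and a progression $\tau_j$ with step $\ell$. Let $Z_j$ and $U_j$ be the suprema over $i\leq j$ of $e^{-\beta\tau_i}\|h\|_{\tau_i}$ and $e^{-\beta\tau_i}|a_+(\tau_i)|$. They are finite by \eqref{eq_upper}. From \eqref{eq_step2} we get $Z_j\leq\frac12Z_j+C_0U_j$, so $Z_j\leq2C_0U_j$. Then \eqref{eq_ode} gives $U_{j+1}\geq(1+c)U_j$. So $U_j$ is attained at $i=j$, and therefore $\|h\|_\tau\leq C|a_+|$. In particular, $a_+$ is an isomorphism on $\mathcal J$.

Let $\mathsf A(\tau)$ be its matrix in a basis $\Rc,\nabla^2z_1,\ldots,\nabla^2z_k$. By \eqref{eq_ode} we have $\partial_\tau\mathsf A=(\mathcal L+O(1/|\tau|))\mathsf A$, whence $|\det\mathsf A|\geq e^{(1+k/2)\tau}|\tau|^{-C}$. Together with \eqref{eq_upper} and Cramer's rule this proves (b).

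(c) Let $h=\nabla^2z$, and suppose that $|a_1|\leq|\tau|^{1/2}|a_0|$ at some time $\tau_1$. By \eqref{eq_ode} and (b), this inequality persists up to time $\tau_\ast$, and meanwhile $\partial_\tau\log|a_0|\geq\frac34$. By (b) we get $|a_0(\tau_\ast)|\geq ce^{-\tau_1/4}|\tau_1|^{-C}|z|$. So $\tau_1$ is bounded below, which shows that $a_0=o(|a_1|)$.

Next, any limit of $\hat h(\tau+s)/|a_1(\tau)|$ as $\tau\to-\infty$ is an ancient solution of $\partial_s\hat h=\mathcal L\hat h$, of weighted norm $O(e^{\beta s})$. It therefore only contains the modes $a_+$, and its $a_0$-component vanishes. Likewise, limits of $\widehat{dz}/|b|$ are ancient solutions of bounded weighted norm, and so lie in the kernel of $\mathcal L$.
\end{proof}

\begin{prop}[nondegeneracy]\label{prop_diam}
Every oval satisfies $q_1>0$ and $\dd\leq|\tau|^C$. In particular, $|t|R\leq|\tau|^C$.
\end{prop}

\begin{proof}
We work with the metric $|t|^{-1}g_t$ at a very negative time. By (B3) and (B4), on $\{|y|\leq4\}$ it differs by $O(|\tau|^{-A})$ from a piece $\bar g=g_B+F^2g_S$ of $M_{\mathsf Q}$, where $A$ is as large as we wish. The fibers of this warped product are $o(1)$-close to the spheres $\{y=\mathrm{const}\}$. We parametrize the base by the mean of $y$ over the fibers. The function $F$ is concave on the orbit space of $M_{\mathsf Q}$, since the curvature is nonnegative.

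By Proposition \ref{prop_trans} there is a basis $z_1,\ldots,z_k$ of $V$ such that, after rescaling, $\nabla^2z_i=y_ig_S+o(1)$ and $|\nabla z_i|\leq|\tau|^C$. Take the trace along the fibers and average over them. For the averages $\bar z_i$ we obtain
\[
\langle\nabla\bar z_i,\nabla\log F\rangle=y_i+o(1)\qquad\text{on }\{|y|\leq3\}.
\]
Hence $|\nabla F|\geq|\tau|^{-C}$ on $\{1\leq|y|\leq3\}$. Moreover, by degree theory the left hand sides have a common zero with $|y|<1$. By Proposition \ref{prop_trans}(c) the vectors $\nabla\bar z_i$ are linearly independent there. So this zero is a critical point of $F$, and hence a global maximum. If $M_{\mathsf Q}$ split off a line, the maximum would be attained along a line, which would cross $\{1\leq|y|\leq3\}$. Thus $q_1>0$.

Following the gradient of $F$, we see that $\log F\leq\max\log F-|\tau|^{-C}$ on $\{|y|=2\}$. Put $N=|\tau|^{C+1}$. Let $x'$ be a point at a large distance $D$ from $\{|y|\leq2\}$, and let $U=d(\cdot,x')$. Then $U-N\log F$ attains its minimum over $\{|y|\leq2\}$ in the interior. At this point the semiconcave function $U$ is differentiable, so $N|\nabla\log F|=1$. The Hessian comparison theorem gives $N\nabla^2\log F\leq g/D$ there. On the other hand, on unit vectors tangent to the fiber,
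\[
\nabla^2\log F=(1+o(1))|\nabla\log F|^2+O(|\tau|^{-A})|\nabla\log F|.
\]
For large $A$ this yields $D\leq2N$. The last claim follows from \eqref{eq_R}.
\end{proof}

\subsection{Stability}

\begin{proof}[Proof of Theorem \ref{thm_stab}]
By Proposition \ref{prop_diam}, the curvature of $|t|^{-1}g_t$, its derivatives and its inverse injectivity radius are bounded by powers of $|\tau|$. Moreover,
\[
c\|h\|_\tau\leq\sup|h|\leq|\tau|^C\|h\|_\tau.
\]
We first record two facts.

\emph{Evolution.} Suppose that $\|h\|_{C^4}\leq\eta$ at time $\tau$, and run the Ricci-DeTurck flow from $g+h$ with background $g_t$. Then $h$ solves \eqref{eq_L} up to an error
\begin{equation}\label{eq_quad}
O(|h||\nabla^2h|+|\nabla h|^2+R|h|^2).
\end{equation}
Let $\eta\leq|\tau|^{-C}$. By Lemma \ref{lem_outer}, Duhamel's formula and Schauder estimates, the solution exists on $[\tau,\tau+\ell]$, satisfies $\|h\|_{C^2}\leq|\tau|^C\eta$, and differs from the linear solution by at most $|\tau|^C\eta^2$. At time $\tau+\ell$, interior estimates bound $\|h\|_{C^l}$ by $|\tau|^{C(l)}\sup|h|$, where the supremum is over the time interval.

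\emph{Correction.} Each mode of type $a_g$ is the Lie derivative of $g_{\cyl}$ along a linear vector field on $\R^k$ or along $\nabla\omega$. Cut off these fields where $|y|$ is comparable to $10\sqrt{\log|\tau|}$. The resulting Lie derivatives of $g$ have bounded norm $\|\cdot\|_\tau$, and their components $a$ agree with the given modes up to $o(1)$. Combine this with Proposition \ref{prop_trans}(b) and the identity $2\nabla^2z=L_{\nabla z}g$. We find that any prescribed components $(a_+,a_g)$ of size $\eta$ are attained by a tensor $T=s\Rc+L_Xg$ with
\[
\|T\|_\tau\leq C\eta,\qquad|t|^{-1}|s|+|t|^{-1/2}\|X\|_{C^l}\leq|\tau|^{C(l)}\eta.
\]
At the end of an evolution step we may move along the perturbed Ricci flow by time $s/2$, and pull back by the time-one flow of $-X$. This replaces $h$ by $h-T$, up to an error whose $C^4$-norm is at most $|\tau|^C$ times the square of $\eta+\sup|h|$.

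Now let $K=8C_0$, and consider the following condition on $h$ at time $\tau$:
\begin{equation}\label{eq_ind}
\|h\|_\tau\leq K\eps',\quad|a_q|\leq\eps',\quad|a_+|+|a_g|\leq\eps'/|\tau|,\quad\|h\|_{C^4}\leq|\tau|^{C_1}\eps'.
\end{equation}
Suppose that it holds with $\eps'\leq|\tau|^{-C}$. By \eqref{eq_step1} and \eqref{eq_ode}, at time $\tau+\ell$ the linear solution satisfies
\[
\|h\|_{\tau+\ell}\leq\tfrac12K\eps',\qquad|a_q|\leq(1+C/|\tau|)\eps',\qquad|a_+|+|a_g|\leq C\eps'/|\tau|.
\]
So the correction $T$ that removes $a_+$ and $a_g$ has norm at most $C\eps'/|\tau|$. All nonlinear errors are at most $|\tau|^C\eps'^2$. The $C^4$-bound is restored by the interior estimates, if $C_1$ is fixed large enough. Hence, after the correction, \eqref{eq_ind} holds at time $\tau+\ell$ with $(1+C/|\tau|)\eps'$ in place of $\eps'$.

Starting at time $\tau_1$, one evolution and one correction produce \eqref{eq_ind} with $\eps'=|\tau_1|^C\eps$. The product of the factors $1+C/|\tau|$ over all later steps is at most $|\tau_1|^C$. So the required smallness persists if $\eps\leq|\tau_1|^{-C}$ with $C$ large. A final evolution over a time at most $\ell$ brings us to $t_0$.
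\end{proof}

\subsection{From the cylindrical region to the whole manifold}

\begin{lemma}[blowup limits]\label{lem_blow}
In an oval, any limit of rescalings by $R(x_i,t_i)$ at points with $t_i\to-\infty$ is the cylinder or $\R^{k-1}\times\mathrm{Bry}$.
\end{lemma}

\begin{proof}
These models form a compact subset $\mathcal B$ of the space of pointed normalized $\kappa$-solutions, on which we fix a metric. The rescalings at $p$ converge to $\mathcal B$. Suppose that the lemma fails. Since $M$ is connected, for each small $\eps>0$ there is then a limit $X$ at distance exactly $\eps$ from $\mathcal B$. If $\eps$ is small, $X$ contains a very fine neck. By (B5), applied in $M$, its center remains the center of a fine neck in the entire past. So the blowdowns of $X$ at this point are cylinders by \cite[Theorem 1.8]{BL}, and $X$ is asymptotically $(n,k)$-cylindrical. Since $\max R(\cdot,t)\to0$ by Proposition \ref{prop_diam}, (B1) gives $\mathsf Q(X)=0$. Thus $X\in\mathcal B$, a contradiction.
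\end{proof}

Let $M$ be an oval and let $(N,\tilde g_t)$ be a closed $n$-dimensional Ricci flow with $\Rm\geq0$, starting at time $t_1$. Let $\Phi_t:M\to N$ solve the harmonic map heat flow $\partial_t\Phi=\Delta_{g_t,\tilde g_t}\Phi$, and put
\[
h=g-\Phi^\ast\tilde g.
\]
With $\Phi_i=d\Phi(e_i)$, the Bochner formula reads
\[
(D_t-\Delta)h_{ij}=2\sum_l\langle\nabla_l\Phi_i,\nabla_l\Phi_j\rangle+2\widetilde{\Rc}(\Phi_i,\Phi_j)-2\sum_l\widetilde{\Rm}(\Phi_i,\Phi_l,\Phi_j,\Phi_l).
\]
If $\Phi$ is 1-Lipschitz, then the right hand side is nonnegative, because $N$ has nonnegative sectional curvature. So the tensor maximum principle preserves the condition $h\geq0$, as in \cite{LT}. We assume this condition from now on. Then $\Phi$ exists as long as both flows do, and $|h|\leq\sqrt n$.

Where $|h|$ is small we have $|\nabla d\Phi|\leq C|\nabla h|$, and the Bochner formula is a quasilinear parabolic system of the form \eqref{eq_L} with error \eqref{eq_quad}. Interior estimates then control the derivatives of $h$, and so the curvature of $N$ along the image. By linearization, Corollary \ref{cor_semi} yields $L_0,\delta_0$ such that solutions of this system on any $\kappa$-solution satisfy
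\begin{equation}\label{eq_small}
|h|\leq\delta\frac{R^2}{R(x,t)^2}\ \text{ on }P_{L_0}(x,t),\quad\delta\leq\delta_0\qquad\Longrightarrow\qquad|h|(x,t)\leq\frac\delta{100}.
\end{equation}
We need a version without smallness.

\begin{lemma}[nonlinear semi-local estimate]\label{lem_nonlin}
Suppose that $N$ is $\kappa'$-noncollapsed below scale $|t_1|^{1/2}$. The following hold with constants that depend only on $M$, $\kappa'$ and the indicated parameters.
\begin{enumerate}
\item[(a)] For every $C_1$ there are $L_1,C_2$ such that if $R(x,t)\leq C_1K$ and $t-2/K\geq t_1$, then for $P=B_t(x,L_1K^{-1/2})\times[t-2/K,t]$ we have
\[
|h|(x,t)\leq\frac1{100}\sup_P\frac{|h|}{(1+R/K)^2}+C_2\sup_{P\cap\{t'\leq t-1/K\}}|h|.
\]
\item[(b)] For every $\delta_1>0$ there is an $L\geq2$ with the following property. Suppose that $t\leq-L$ and $t-L^2/R(x,t)\geq t_1$. Suppose also that, at each time, $\Phi$ is injective on the set of those points of $P_L(x,t)$ that are centers of $\delta_1$-necks and satisfy $R\leq\delta_1R(x,t)$. Then
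\[
|h|(x,t)\leq\frac1{100}\sup_{P_L(x,t)}\frac{R(x,t)^2}{R^2}|h|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In both parts we take a sequence of counterexamples with $L_1,C_2\to\infty$ or $L\to\infty$. We rescale by $K$ or by $R(x,t)$, move $t$ to $0$, and put $\delta_i=|h_i|(x_i,0)$. The domains subconverge to a flow $X$ that is flat or a $\kappa$-solution.

We first note a continuation property: if $h_i\to0$ locally uniformly on some open time interval, then $h_i\to0$ locally smoothly at all later times up to $0$. Indeed, at a time in that interval the targets subconverge smoothly to a quotient of $X$. By pseudolocality \cite{Lu} and uniqueness \cite{CZ}, applied on successive intervals of fixed length, they converge to the flow of this quotient up to time $0$. The maps then subconverge to a 1-Lipschitz harmonic map heat flow that starts from a local isometry, and such a flow remains a local isometry.

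(a) Here $h_i/\delta_i\to0$ for times in $[-2,-1]$, so $\delta_i\to0$ by the continuation property. Then $h_i/\delta_i$ subconverges to a nonzero bounded solution of \eqref{eq_L} that vanishes at time $-1$. This is impossible.

(b) Here $|h_i|\leq100\delta_iR^2$. By \eqref{eq_small} we may assume that $\delta_i\to\delta>0$. We apply Lemma \ref{lem_blow}.

Suppose that $X$ is the cylinder. At early times the $h_i$ are uniformly small, and they subconverge to a solution with $|h|\leq CR^2$. By \eqref{eq_small}, the supremum of $|h|/R^2$ over these times is zero. The continuation property gives $\delta=0$, a contradiction.

Suppose that $X=\R^{k-1}\times\mathrm{Bry}$. Let $r$ be the distance from the edge $\R^{k-1}\times\{\text{tip}\}$. Recall that $R\sim c/r$ and $\partial_rR\sim-c/r^2$ as $r\to\infty$, where $c>0$ determines the scale of the soliton. For large $r$ the $h_i$ are small, so the targets have bounded curvature at the corresponding image points. By noncollapsing, \cite[Corollary 11.6]{Per} and the Harnack inequality, the targets subconverge to a $\kappa'$-solution $\tilde X$. The maps subconverge to a 1-Lipschitz harmonic map heat flow $\Phi:X\to\tilde X$. For large $r$ it is injective and satisfies $|\nabla^jh|\leq C_jR^{2+j/2}$.

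Consider a worldline in $X$ off the edge, and let $t\to-\infty$. The map $\Phi$ is an almost isometric embedding of balls of radius $\gg|t|^{1/2}$ around it, and its image stays within distance $O(|t|^{1/2})$ of a fixed worldline in $\tilde X$. So $\tilde X$ is asymptotically $(n,k)$-cylindrical. On balls of radius $O(|t|^{1/2})$ around that worldline we have $|t|^{3/2}|\nabla R|=O(|t|^{-1/2})$. Hence $\mathsf Q(\tilde X)=0$ by (B2). Now (B1) and a comparison of $|\nabla R|/R^2$ for $r\to\infty$ show that $\tilde X$ is a copy of $X$, of the same scale.

Let $\zeta$ be a Euclidean coordinate on $\tilde X$. Then $\square(\zeta\circ\Phi)=0$ and $|\nabla^2(\zeta\circ\Phi)|\leq|\nabla d\Phi|\leq CR^2$. So this Hessian vanishes, by Proposition \ref{prop_liou}. As $h\to0$ for $r\to\infty$, the functions $\zeta\circ\Phi$ are orthonormal Euclidean coordinates on $X$. Since $\Phi$ is 1-Lipschitz, it is the product of an isometry of $\R^{k-1}$ and a map $\Phi':\mathrm{Bry}\to\mathrm{Bry}$.

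From $R\circ\Phi'=R+O(R^3)$ we get $r\circ\Phi'=r+O(1/r)$. Applying the Lipschitz bound along outgoing radial rays yields $r\circ\Phi'\geq r$. The map $\Phi'$ is proper and of degree $\pm1$, hence onto. So it fixes the tip, and therefore $r\circ\Phi'=r$. Thus $\Phi'$ maps radial rays to radial rays. The induced map of $S^m$ is an isometry, because $h\to0$ at infinity. Hence $h\equiv0$, contradicting $\delta>0$.
\end{proof}

\begin{prop}[global closeness]\label{prop_close}
Let $M^0,M^1$ be ovals with the same invariant. For every $A'$ and all sufficiently negative $t$ there is a diffeomorphism $\psi:M^1\to M^0$ with $\|\psi^\ast g^0_t-g^1_t\|_{C^4}\leq|\tau|^{-A'}$.
\end{prop}

\begin{proof}
Let $A$ be large and $\tau_1$ very negative, and rescale so that $t_1=-1$. Put $Y=A\sqrt{\log|\tau_1|}$, $\eps=|\tau_1|^{-1/2}$ and $r=|y|$. By (B2) and (B3), on $\{r\leq10Y\}$ both metrics are $\eps$-close to $g_{\cyl}$, and they differ by at most $e^{-Y^2}$, in $C^{10}$.\\

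\emph{Step 1: capping off.} We use a conformal change as in Hamilton's surgery \cite{Ham97}. Let $f(r)=0$ for $r\leq Y$, and $f(r)=Y^{-3}e^{-10/(r-Y)}$ for $Y<r\leq Y+3$. Then $0\leq f'\leq3f''$ and $f'\leq Y^{-3}$. Up to a positive factor, the curvature operator of $e^{-2f}g^1$ is $\Rm+\mathsf S\wedge g^1$, where
\[
\mathsf S=\nabla^2f+df^2-\tfrac12|df|^2g^1\geq\frac{f'}{2r}dy^2-C(\eps+f')f'g^1.
\]
Since $\Rm\geq0$, we have $\Rm\geq(f'/r)\Rm$. Moreover, $\Rm$ is $C\eps$-close to the curvature operator of the cylinder, which is positive on $\Lambda^2TS^m$, while $dy^2\wedge g_{\cyl}$ is positive on the orthogonal complement. As $r(\eps+f')$ is small, we get $\Rm+\mathsf S\wedge g^1\geq cf'/r$.

For $r\geq Y+1$ this lower bound is at least $cY^{-4}\gg\eps$. So we can cut off $g^1-g_{\cyl}$ between $Y+1$ and $Y+2$ and keep the curvature operator positive. Beyond $Y+2$ the metric has the form
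\[
d\rho^2+\alpha(\rho)^2g_{S^{k-1}}+\gamma(\rho)^2g_{S^m},
\]
with unit round metrics on the spheres. Here $\alpha$ and $\gamma$ are concave, and $0\leq\alpha'\leq1$ and $-1\leq\gamma'\leq0$. These conditions imply $\Rm\geq0$. Continue $\alpha$ and $\gamma$ beyond $r=Y+3$ subject to the same conditions, over a bounded distance, so that $\alpha$ becomes constant and the sphere $S^m$ closes up smoothly. We obtain a metric $\tilde g$ on $N=S^n$ with uniformly bounded geometry and $\Rm\geq0$, and with $\Rm>0$ somewhere.

Define $\Phi:M^1\to N$ to be the identity on $\{r\leq Y+3\}$. Beyond this set, keep the two angular variables fixed and let $\rho$ increase with slope at most $e^{-f(Y+3)}$, until the core $\{\gamma=0\}$ is reached. After a pause there, freeze the $S^m$-variable at a point $\sigma_0$, and let the radial variable decrease with slope at most $\frac12$, until the point $(0,\sigma_0)$ is reached. This happens before $r=5Y$, and we extend $\Phi$ as a constant map to the rest of $M^1$.

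On $\{r\leq Y+1\}$ the map is 1-Lipschitz since $f\geq0$. On $\{r\geq Y+1\}$ its Lipschitz constant is at most $1-cY^{-3}+C\eps<1$. The same formula defines a map on $M^0$. After multiplying $\tilde g$ by $1-Ce^{-Y^2}$, both maps are 1-Lipschitz. On $\{r\leq Y\}$ they are injective and satisfy $\|h\|_{C^{10}}\leq Ce^{-Y^2}$.

Evolve $\tilde g$ by Ricci flow. It has $\Rm>0$ for $t>-1$, and it is smooth until it shrinks to a round point \cite{BW}. For $t<0$ it is uniformly noncollapsed below scale $1$ \cite{Per}. Let $M$ be either of the two ovals, and evolve $\Phi:M\to N$ by harmonic map heat flow.\\

\emph{Step 2: the barrier.} Let $\xi=d_t(\cdot,p)$. By Proposition \ref{prop_diam} we can fix $B_0$ such that, for $t_0=-|\tau_1|^{-B_0}$, we have $\xi\leq1$ on $M\times[2t_0,t_0]$. For large constants $B$ and $\Lambda$, independent of $A$, put
\[
\theta=\frac Y{8\Lambda B},\qquad K=B\theta^2,\qquad w=\Big(1+\frac RK\Big)^2\exp\Big(\Lambda K(t+1)+\theta\big(\xi-\tfrac Y4\big)\Big).
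\]
We claim that $|h|<w$ for $t\leq t_0$, as long as $N$ is smooth. The constants are chosen in this order: $\delta_1$ as in Step 3; $L$ by Lemma \ref{lem_nonlin}(b); $C_1\geq1$ such that $R\geq R(x,t)/C_1$ on $P_L(x,t)$; $L_1$ and $C_2$ by Lemma \ref{lem_nonlin}(a); and finally $B$ and $\Lambda$.

Consider first the times with $t+1\leq L^2/K$, where $L^2/K=O(Y^{-2})$. If $\xi\geq Y/3$, then $w>\sqrt n$. On $\{r\leq0.9Y\}$ both flows have bounded geometry and $h$ remains small, so $\square|h|^2\leq C|h|^2$. Compare $|h|^2$ with
\[
Ce^{-2Y^2+C(t+1)}+\exp\big(Y(\sqrt{1+r^2}-0.9Y)+CY^2(t+1)\big).
\]
For $\xi\leq Y/3$ this gives $|h|^2\leq Ce^{-Y^2/2}<w^2$. So the claim holds for these times.\\

\emph{Step 3: injectivity on necks.} Suppose that $|h|\leq w$ up to time $t'$. We show that if $\delta_1$ is small and $B$ is large, then $\Phi_{t'}$ is injective on the set of centers of $\delta_1$-necks at which $R\geq K$ and $w\leq\delta_1$.

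Let $x'$ be such a point. For $t''\leq t'$ put $s=t'-t''+R(x',t')^{-1}$, and consider the balls $B_{t''}(x',D\sqrt s)$, where $D$ is a large fixed number. By (B5), these balls lie in fine necks of scale comparable to $\sqrt s$. By distance distortion, $\xi\leq\xi(x',t')+C\sqrt s$ on them. Hence, on these balls,
\[
w\leq C\delta_1\exp\big(C\theta\sqrt s-\Lambda K(t'-t'')\big)\leq C\delta_1,
\]
where we used $R(x',t')\geq K=B\theta^2$. So $|h|\leq C\delta_1$ there. In particular, the ball at time $-1$ lies in $\{\xi<Y/4\}$, where the initial data are smoothly small. It follows that $|\nabla h|\leq C\delta_1s^{-1/2}$ on the balls of half the radius.

Now lift the worldline of $N$ through $\Phi_{t'}(x')$ backwards in time, starting at $x'$. The lift moves with speed $|d\Phi^{-1}(\Delta\Phi)|\leq s^{-1/2}$. By distance distortion it stays within distance $C\sqrt s$ of $x'$, where $C$ does not depend on $D$. So it exists back to time $-1$, and it ends in the region where $\Phi$ is injective. Two points with the same image would give two distinct lifts of one worldline ending in this region, which is impossible.\\

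\emph{Step 4: conclusion.} Suppose that $|h|=w$ holds for the first time at $(x,t)$. Then $t+1>L^2/K$ and $w(x,t)\leq\sqrt n$. By \eqref{eq_dist}, for large $B$ the factor $e^{\theta\xi}$ is at most twice its value at $(x,t)$ on the parabolic neighborhoods used below.

If $R(x,t)\leq C_1K$, then Lemma \ref{lem_nonlin}(a) gives
\[
|h|(x,t)\leq\big(\tfrac1{50}+Ce^{-\Lambda}\big)w(x,t).
\]
This is a contradiction for large $\Lambda$.

If $R(x,t)\geq C_1K$, then on $P_L(x,t)$ we have $R\geq K$, and so
\[
w\leq8w(x,t)R^2/R(x,t)^2.
\]
In particular, $w\leq8\sqrt n\,\delta_1^2\leq\delta_1$ at the points with $R\leq\delta_1R(x,t)$. So Step 3 provides the injectivity required in Lemma \ref{lem_nonlin}(b). The lemma gives $|h|(x,t)\leq\frac8{100}w(x,t)$, again a contradiction. This proves the claim.

Since $\Lambda K=\theta Y/8$, at all points with $\xi\leq1$ and $t\leq t_0$ we obtain
\[
|h|\leq|\tau_1|^Ce^{-\theta Y/10}=|\tau_1|^{C-A^2/(80\Lambda B)},
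\]
where $C$ is independent of $A$. In particular, the curvature of $N$ at $\Phi_t(p)$ remains bounded, so $N$ is smooth up to time $t_0$. The estimate holds on all of $M\times[2t_0,t_0]$, and interior estimates upgrade it to $C^4$ at time $t_0$. At that time both maps $M^0\to N$ and $M^1\to N$ are local diffeomorphisms onto $S^n$, and hence diffeomorphisms. We take $\psi$ to be the second map followed by the inverse of the first. Since $A$ is arbitrary, and $\tau_0=\tau_1+B_0\log|\tau_1|$ takes all sufficiently negative values, the proposition follows.
\end{proof}

It remains to combine the above results.

\begin{proof}[Proof of Theorem \ref{thm_uniq}]
Let $(M,g_t)$ be an oval with invariant $\mathsf Q$. By Proposition \ref{prop_diam} we have $q_1>0$, so $(M_{\mathsf Q},g'_t)$ is an oval as well. Fix $t_0\leq t_\ast$. We apply Proposition \ref{prop_close} with large $A'$ at times $t_1\to-\infty$, and then Theorem \ref{thm_stab}. This gives times $s_i$ and diffeomorphisms $\psi_i$ with $\psi_i^\ast g'_{s_i}\to g_{t_0}$ in $C^2$.

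The volume and the curvature of $g'_{s_i}$ are bounded. So the $s_i$ subconverge to a time $s$ at which the maximal extension of $g'$ is smooth, and the $\psi_i$ subconverge to an isometry from $g_{t_0}$ to $g'_s$. By forward uniqueness and backward uniqueness \cite{Kot}, the two flows agree up to a translation in time. Finally, $\mathsf Q$ is unique because it is invariant under isometries and time translations.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_4d}]
Apply Theorem \ref{thm_uniq} with $n=4$ and $k=2$. By (B1), rescaling multiplies $(q_1,q_2)$ by an arbitrary positive constant, and by (B4) every pair with $0<q_1\leq q_2$ occurs.
\end{proof}

\begin{thebibliography}{CDDHS}

\bibitem[ADS]{ADS} S. Angenent, P. Daskalopoulos and N. Sesum, \emph{Uniqueness of two-convex closed ancient solutions to the mean curvature flow}, Ann. of Math. 192 (2020).

\bibitem[BK]{BK} R. Bamler and B. Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities}, Acta Math. 228 (2022).

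\bibitem[BL1]{BL_mcf} R. Bamler and Y. Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

\bibitem[BL2]{BL} R. Bamler and Y. Lai, \emph{Cylindrical Ricci flows and the PDE--ODI principle}, arXiv:2611.29246.

\bibitem[BW]{BW} C. B\"ohm and B. Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008).

\bibitem[BDNS]{BDNS} S. Brendle, P. Daskalopoulos, K. Naff and N. Sesum, \emph{Uniqueness of compact ancient solutions to the higher-dimensional Ricci flow}, J. Reine Angew. Math. 795 (2023).

\bibitem[BDS]{BDS} S. Brendle, P. Daskalopoulos and N. Sesum, \emph{Uniqueness of compact ancient solutions to three-dimensional Ricci flow}, Invent. Math. 226 (2021).

\bibitem[CZ]{CZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

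\bibitem[CL]{CL} J. H. Cho and Y. Li, \emph{Ancient solutions to the Ricci flow with isotropic curvature conditions}, Math. Ann. 387 (2023).

\bibitem[CDDHS]{CDDHS} B. Choi, P. Daskalopoulos, W. Du, R. Haslhofer and N. Sesum, \emph{Classification of bubble-sheet ovals in $\R^4$}, Geom. Topol. 29 (2025).

\bibitem[CH]{CH} K. Choi and R. Haslhofer, \emph{Classification of ancient noncollapsed flows in $\R^4$}, arXiv:2412.10581.

\bibitem[Den]{Deng} Y. Deng, \emph{Classification of four-dimensional $\kappa$-noncollapsed steady gradient Ricci solitons with nonnegative sectional curvature}, arXiv:2611.39905.

\bibitem[Ham1]{Ham86} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).

\bibitem[Ham2]{Ham97} R. Hamilton, \emph{Four-manifolds with positive isotropic curvature}, Comm. Anal. Geom. 5 (1997).

\bibitem[Has1]{Has} R. Haslhofer, \emph{Uniqueness and stability of singular Ricci flows in higher dimensions}, arXiv:2110.03412.

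\bibitem[Has2]{Has4} R. Haslhofer, \emph{On $\kappa$-solutions and canonical neighborhoods in 4d Ricci flow}, J. Reine Angew. Math. 811 (2024).

\bibitem[Kot]{Kot} B. Kotschwar, \emph{Backwards uniqueness for the Ricci flow}, Int. Math. Res. Not. (2010).

\bibitem[LT]{LT} M.-C. Lee and L.-F. Tam, \emph{Rigidity of Lipschitz map using harmonic map heat flow}, arXiv:2207.11017.

\bibitem[Lu]{Lu} P. Lu, \emph{A local curvature bound in Ricci flow}, Geom. Topol. 14 (2010).

\bibitem[MZ]{MZ} F. Merle and H. Zaag, \emph{Optimal estimates for blowup rate and behavior for nonlinear heat equations}, Comm. Pure Appl. Math. 51 (1998).

\bibitem[Per]{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\end{thebibliography}

\end{document}
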